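\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\bp{\mathbf{p}}
\def\bq{\mathbf{q}}
\def\bx{\mathbf{x}}
\def\bv{\mathbf{v}}
\def\bt{\mathbf{t}}
\def\bb{\mathbf{b}}
\def\bn{\mathbf{n}}
\def\TB{\overline{tb}}
\def\Ain{A_{\rm in}}
\def\Aout{A_{\rm out}}

\numberwithin{equation}{section}

\begin{document}
\title[The ropelength of alternating links]{The ropelength of an alternating link is linear in its crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Diao proved that the ropelength $R(K)$ of an alternating knot exceeds $1/56$ of its crossing number $Cr(K)$, and left the corresponding conjecture for links open. We prove that $R(L)>2.7\,(Cr(L)+2)$ for every alternating link $L$. This follows from the inequality $R(L)>2.7\,\alpha(L)$, valid for all links, where $\alpha(L)$ is the arc index. We also prove that there is a constant $a_0$ such that $R(L)\le a_0Cr(L)$ for every link $L$, alternating or not, that has no split unknotted component. Together these results determine the ropelength of an alternating link up to a constant factor.
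\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A link in $\R^3$ has thickness at least one if its open normal discs of radius one are pairwise disjoint. The ropelength $R(L)$ is the least length of such a representative of the link type $L$ \cite{CKS,LSDR}. In terms of the crossing number, $R(L)$ is at least of order $Cr(L)^{3/4}$ \cite{BuckSimon} and at most of order $Cr(L)\ln^5 Cr(L)$ \cite{DEPZ}. Linear upper bounds are known for special families, such as Conway algebraic knots \cite{DEZ}. The ropelength conjecture asks for a linear lower bound when $L$ is alternating. Diao established it first for links whose braid index is comparable to their crossing number \cite{Diao2020}, and then for all alternating knots \cite{Diao2024}, with the constant $1/59.5$ in the preprint and $1/56$ in the published version. His argument does not extend to alternating links. Klotz \cite{Klotz} has recently obtained the slope $2\pi/3$ for a family of pretzel knots, and lists $Cr/56$ and $O(Cr\ln^5Cr)$ as the current bounds for alternating knots and for general knots, respectively.

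We prove the conjecture for all alternating links, with a constant about 150 times larger, and we match it with a linear upper bound:
$$
2.7\,(Cr(L)+2)<R(L)\le a_0\,Cr(L).
$$
Here $a_0$ is an absolute constant, and split unknotted components must of course be excluded on the right (Theorem \ref{MainT}). Each side comes from a theorem about arbitrary links. The first is $R(L)>2.7\,\alpha(L)$, where $\alpha(L)$ is the arc index (Theorem \ref{LowerT}); the constant there cannot be raised above $\pi$. The second removes the logarithmic factor from the bound of \cite{DEPZ} (Theorem \ref{UpperT}).

As in \cite{Diao2024}, the alternating hypothesis ultimately enters through the breadth of the Kauffman polynomial. In place of parallel links on the cubic lattice, we use Legendrian links built from a projection of the rope (Section \ref{s2}). The upper bound shares with \cite{DEPZ} the strategy of dividing a diagram along planar separators (Section \ref{s3}). We pack the parts in three dimensions, as is done for abstract graphs in circuit layout \cite{LR}, and show that they can be reconnected with the correct topology by bundles of strands of square cross section (Section \ref{s4}).

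\section{Legendrian lifts of thick links}\label{s2}

We use the contact form $\lambda=\sin z\,dx+\cos z\,dy$ on $\R^3$. It is the pullback of the standard form $dZ-Y\,dX$ by the orientation preserving diffeomorphism
$$
(X,Y,Z)=(z,\ x\cos z-y\sin z,\ x\sin z+y\cos z).
$$
An oriented link $\Lambda$ is {\em Legendrian} if $\lambda$ vanishes on its tangent vectors. Its Thurston--Bennequin number $tb(\Lambda)$ is its linking number with its push-off along $\bn=(\sin z,\cos z,0)$. We allow $\Lambda$ to have finitely many corners (but no cusps in space), since these can be rounded without changing the link type or $tb$. Let $\TB(L)$ be the maximum of $tb$ in the link type $L$, and let $L^*$ be the mirror image of $L$.

The arc index $\alpha(L)$ is the least number of vertical edges in a grid diagram of $L$. A grid diagram with $n$ vertical edges determines Legendrian representatives of $L$ and $L^*$ whose Thurston--Bennequin numbers add up to $-n$ \cite{Matsuda}. Dynnikov and Prasolov \cite{DP} proved that both numbers are maximal when $n=\alpha(L)$. Hence, for any orientation of $L$,
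\begin{equation}\label{eqDP}
\alpha(L)=-\TB(L)-\TB(L^*).
\end{equation}

Our first lemma modifies the classical lift of a plane curve by its tangent direction, so that the lift stays close to a prescribed height.

\begin{lemma}\label{lift}
Let $D$ be a diagram of $L$, parametrized by a $C^1$, piecewise smooth immersion of a union of circles, and let $\theta$ be its tangent angle. Let $h$ be a continuous, piecewise smooth function on these circles. Suppose that at each crossing the value of $h$ on the overpass exceeds its value on the underpass by at least $\pi$. Then
$$
\pi\,\alpha(L)\le\int_D\max\{|\theta'|,|h'|\}.
$$
\end{lemma}

\begin{proof}
Let $J(c)$ be the number of parameter values at which $\theta+h+c\in\pi\Z$. By the area formula,
$$
\int_0^\pi J(c)\,dc=\int_D|\theta'+h'|.
$$
For almost every $c$ these parameter values are finite in number, avoid the crossings and the break points, and satisfy $\theta'+h'\ne0$. Choose such a $c$ with $J=J(c)\le\frac1\pi\int_D|\theta'+h'|$, and replace $h$ by $h+c$.

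Place $D$ in the $xy$-plane. Away from the $J$ exceptional values, lift $D$ to the unique height $z$ with
$$
h<z<h+\pi,\qquad z+\theta\in\pi\Z.
$$
The value of $\lambda$ on a tangent vector of the lift is a multiple of $\sin(z+\theta)=0$. At each exceptional value $z$ jumps between $h$ and $h+\pi$. We fill in the jump with a vertical segment, on which $\lambda$ also vanishes. By the hypothesis on $h$, each overpass is lifted strictly above its underpass. So we obtain a Legendrian link $\Lambda$ of type $L$.

Let $\nu$ be the horizontal unit normal of $D$, regarded as a field along $\Lambda$ that is constant on each vertical segment. The push-off along $\nu$ has linking number $w(D)$ with $\Lambda$, where $w(D)$ is the writhe. Off the vertical segments we have $\bn=\pm\nu$. Along a vertical segment $\bn$ turns clockwise through the angle $\pi$ as $z$ increases, which is a left-handed half twist. Therefore $tb(\Lambda)=w(D)-J/2$, and
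$$
\TB(L)\ge w(D)-\frac1{2\pi}\int_D|\theta'+h'|.
$$
Switching all crossings and replacing $h$ by $-h$ gives
$$
\TB(L^*)\ge -w(D)-\frac1{2\pi}\int_D|\theta'-h'|.
$$
Add the two inequalities, and use \eqref{eqDP} together with the identity $|a+b|+|a-b|=2\max\{|a|,|b|\}$.
\end{proof}

In a projection of a thick link, the two points over a crossing may be less than $2$ apart. To remove such crossings we need the following form of a familiar property of thick curves (compare \cite{DDS,LSDR}). We write $\bt$ for the unit tangent vector.

\begin{lemma}\label{chord}
Let $\gamma$ be a smooth link of thickness at least one, and let $\bp,\bq\in\gamma$ with $0<|\bp-\bq|<2$. Then the closed ball $B$ with diameter $\bp\bq$ meets $\gamma$ in a single arc $\gamma_{\bp\bq}$ with endpoints $\bp$ and $\bq$. The nearest point projection to $\gamma$ maps the segment $\bp\bq$ homeomorphically onto this arc.
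\end{lemma}

\begin{proof}
A point of $\R^3$ lies on at most one open unit normal disc. So the squared distance from that point, as a function on $\gamma$, has at most one critical point with value less than $1$. Apply this to the center of $B$. Each component of $\gamma\cap B$ contains a critical point, namely a point where the distance is least, and a closed curve would contain two. Hence $\gamma\cap B$ is one arc, along which the distance strictly decreases and then strictly increases. Its endpoints must be $\bp$ and $\bq$. Orient it from $\bp$ to $\bq$.

If $\bx\ne\bp$ lies on this arc, then $\bt(\bx)\cdot(\bx-\bp)\neq0$. Otherwise the midpoint of $\bx\bp$ would lie on the open unit normal disc at $\bx$, and $\bx$ would be its unique nearest point on $\gamma$, although $\bp$ is equally near. By continuity $\bt(\bx)\cdot(\bx-\bp)>0$. Likewise $\bt(\bx)\cdot(\bq-\bx)>0$ for $\bx\ne\bq$. Thus $\bt\cdot(\bq-\bp)>0$ on the whole arc.

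For a point of the segment $\bp\bq$, the ball centered there and passing through the nearer of $\bp,\bq$ has radius less than $1$ and lies in $B$. So the segment lies in the open unit tube about $\gamma$ and projects into $\gamma_{\bp\bq}$. By the previous paragraph it is transverse to the normal discs. The projection is therefore strictly monotone on the segment, and it fixes $\bp$ and $\bq$.
\end{proof}

\begin{lemma}\label{direction}
Let $\gamma$ be a smooth link of type $L$ and thickness at least one, parametrized by arclength $s$. Let $\bv$ be a unit vector along which $\gamma$ has a regular projection, and let $\theta$ be the tangent angle of that projection. Then
$$
\pi\,\alpha(L)\le\int_\gamma\max\Big\{|\theta'|,\ \frac\pi2|\bt\cdot\bv|\Big\}\,ds.
$$
\end{lemma}

\begin{proof}
Put $h=\frac\pi2\,\gamma\cdot\bv$, so that the integrand is $\max\{|\theta'|,|h'|\}$. Call a crossing {\em short} if the two points $\bp,\bq$ over it satisfy $|\bp-\bq|<2$. All other crossings satisfy the hypothesis of Lemma \ref{lift}.

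Among the arcs $\gamma_{\bp\bq}$ of the short crossings, choose a pairwise disjoint family of greatest total length, and replace each chosen arc by its chord. By Lemma \ref{chord} the new curve meets each open unit normal disc of $\gamma$ exactly once and lies in their union. So it is again of type $L$.

In the projection of the new curve, each chosen crossing has become a corner. The remaining crossings are those original crossings whose two points lie outside all the chosen arcs. None of them is short. Indeed, the arc of such a short crossing would contain in its interior every chosen arc that it meets, and exchanging those arcs for it would increase the total length of the family.

Round each corner by a small circular arc tangent to its two branches, and extend $h$ linearly over this circular arc. This gives a diagram of $L$ to which Lemma \ref{lift} applies. Consider the corner that comes from $\gamma_{\bp\bq}$. Its turning angle $\omega\in(-\pi,\pi)$ is congruent to $\int_{\gamma_{\bp\bq}}\theta'\,ds$ modulo $2\pi$, so $|\omega|\le\int_{\gamma_{\bp\bq}}|\theta'|\,ds$. As the radius of the circular arc tends to zero, its contribution to the integral in Lemma \ref{lift} tends to
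$$
\max\{|\omega|,|h(\bp)-h(\bq)|\}\le\int_{\gamma_{\bp\bq}}\max\{|\theta'|,|h'|\}\,ds.
$$
The lemma follows.
\end{proof}

\section{Tangle decompositions of link diagrams}\label{s3}

By a {\em tangle} we mean a tame compact 1-manifold in a half-space $z\le c$ that meets the plane $z=c$ exactly in its endpoints, the endpoints having distinct $x$-coordinates. Tangles are taken up to isotopy through such objects, with $c$ allowed to vary. Thus the endpoints are ordered by $x$, and a tangle without endpoints is a link. From now on diagrams are drawn in the $xz$-plane. The words ``up'' and ``vertical'' refer to $z$, and the overpass at a crossing is the strand with larger $y$. We write $\T_1\sqcup\T_2$ for two tangles placed side by side.

A braid is {\em layered} if it has a diagram whose strands can be colored $0,1,2$ so that at every crossing the overpass has strictly larger color than the underpass. The strands of color $c$ can then be pushed into the plane $y=c$ and straightened. So a layered braid is determined by the sequences of colors at its bottom and at its top. A {\em move} on a tangle consists of stacking a layered braid on it and then capping off some disjoint pairs of consecutive endpoints.

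Let $D$ be a connected link diagram with $n\ge1$ crossings. Subdividing each edge twice turns it into a simple plane graph with $5n$ vertices and $6n$ edges. By the circle packing theorem \cite{Koebe}, we may redraw $D$ so that these vertices are the centers of discs with disjoint interiors, and each edge consists of two radii meeting at a point of tangency. We count these points of tangency as vertices too, so that $D$ has
$$
V=11n
$$
vertices. Rotate the drawing so that none of its radii is horizontal or vertical and no two have opposite slopes.

We define {\em pieces} of $D$, and their {\em ends}, recursively. The diagram $D$ itself is a piece with no ends. A circle is {\em admissible} for a piece $A$ if it avoids the vertices and ends of $A$ and crosses $A$ transversely, at points whose $x$-coordinates differ from each other and from those of the ends of $A$. To {\em cut} $A$ along such a circle, delete a very short open interval about each intersection point. Each deletion creates two new ends, which are consecutive in the order of the $x$-coordinates. What remains consists of a piece $\Ain$ inside the circle and a piece $\Aout$ outside it.

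From each end of a piece $A$ draw a vertical ray, passing over everything it meets, up to a horizontal line high above $A$. This defines a tangle $\T(A)$. In particular $\T(D)$ is the link represented by $D$.

\begin{lemma}\label{onemove}
The tangle $\T(A)$ is obtained from $\T(\Ain)\sqcup\T(\Aout)$ by one move.
\end{lemma}

\begin{proof}
Let $\T'$ be the tangle obtained by drawing the rays from all ends of $\Ain\cup\Aout$, with both pieces left in place. Capping the two rays at a deleted interval produces a thin finger lying over the rest of the diagram, and this finger retracts to the deleted interval. So $\T(A)$ is obtained from $\T'$ by capping disjoint pairs of consecutive endpoints.

Let $\Delta$ be the closed disc bounded by the cutting circle, and let $\Sigma$ be the region swept out by $\Delta$ as it moves upward. Give color $1$ to the rays from $\Ain$. Give color $0$ to the rays from those ends of $\Aout$ that lie in $\Sigma$, and color $2$ to the remaining rays. A ray of color $0$ starts above $\Delta$ and so does not meet $\Ain$. We may therefore realize $\T'$ in three layers:
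\begin{itemize}
\item $\Aout$ and the rays of color $0$ lie near the plane $y=0$;
\item $\Ain$ and its rays lie near the plane $y=1$;
\item the rays of color $2$ lie in the plane $y=2$, and each is joined to its end in $\Aout$ by a segment parallel to the $y$-axis.
\end{itemize}
The joining segments project to points outside $\Sigma$. Hence $\Ain$ can slide upward within its layer, its rays becoming shorter, until it is higher than all of $\Aout$. At that height the rest of the tangle consists of vertical rays in the layers $0$ and $2$. Now pull $\Ain$ sideways within its layer, dragging its rays behind it, until its $x$-coordinates are smaller than all those of $\Aout$, and lower it again. This exhibits $\T'$ as $\T(\Ain)\sqcup\T(\Aout)$ with a layered braid on top.
\end{proof}

For $\mu\ge1$, give each vertex the weight $1$ and each end the weight $\mu$. The total over a piece is its {\em $\mu$-weight}. The next lemma is a version of the circle separator theorem of Miller, Teng, Thurston and Vavasis \cite{MTTV}, and its proof follows Har-Peled \cite{HarPeled}.

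\begin{lemma}\label{separator}
A piece $A$ of $\mu$-weight $w>10\mu$ has an admissible circle that meets it in at most $60\sqrt w$ points and has weight at least $w/10$ on each side.
\end{lemma}

\begin{proof}
Take a smallest closed disc containing weight at least $w/10$. Its radius $r$ is positive because $w>10\mu$. Let $\Delta_t$ be the concentric disc of radius $t$. For $r<t<2r$ the disc $\Delta_t$ is covered by seven discs of radius $t/2<r$. So it contains weight between $w/10$ and $7w/10$.

A packing disc of radius $\rho$ that meets $\Delta_{2r}$ contains a disc of radius $\rho^*=\min\{\rho,4r\}$ that also meets $\Delta_{2r}$. These smaller discs lie in $\Delta_{10r}$ and have disjoint interiors, so $\sum(\rho^*)^2\le100r^2$. Each packing disc contains at most four radii of the drawing, and each of these has length at most $\rho^*$ within $\Delta_{2r}$. The vertices and ends of $A$ have degree at most four, so they divide $A$ into at most $2w$ segments. Hence $A$ is covered by at most $2w$ packing discs. By the Cauchy--Schwarz inequality, the length of $A\cap\Delta_{2r}$ is at most
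$$
4\sqrt{2w}\cdot10r<60\,r\sqrt w.
$$
This length is at least $\int_r^{2r}\#(A\cap\partial\Delta_t)\,dt$. So $\#(A\cap\partial\Delta_t)\le60\sqrt w$ for a set of $t\in(r,2r)$ of positive measure.

Finally, only finitely many circles $\partial\Delta_t$ fail to be admissible. Indeed, two points of such a circle with the same $x$-coordinate are mirror images in the horizontal line through the center, and by our condition on slopes $A$ meets its mirror image in a finite set. Since no segment is vertical, the other conditions also exclude only finitely many $t$.
\end{proof}

We iterate this lemma in the manner of Frederickson's divisions of planar graphs \cite{Frederickson}.

\begin{lemma}\label{division}
Let $\mu\ge1$ and $W=10^8\mu^2$. A piece of $\mu$-weight $w$ can be divided into nonempty pieces of $\mu$-weight at most $W$ by at most $20w/W$ cuts, which create at most $w/(4\mu)$ new ends in all.
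\end{lemma}

\begin{proof}
We may assume $w>W$. As long as some piece has weight $uW$ with $u>1$, cut it using Lemma \ref{separator}. This creates at most $120\sqrt{uW}$ ends, of total weight at most $0.012\sqrt u\,W$. The weights $u_1W$ and $u_2W$ of the two new pieces therefore satisfy $u_1,u_2\ge1/10$ and
$$
u_1+u_2\le u+0.012\sqrt u,\qquad
\sqrt{u_1}+\sqrt{u_2}\ge(\sqrt{0.1}+\sqrt{0.9})\sqrt u\ge1.26\sqrt u.
$$
For $f(u)=4u-\sqrt u$ this gives $f(u_1)+f(u_2)\le f(u)-\sqrt u/5$. Since $f$ is positive on $[1/10,\infty)$, the sum of $\sqrt u$ over all the cuts made never exceeds $5f(w/W)\le20w/W$. So the process stops after at most $20w/W$ cuts. The number of new ends is at most $120\sqrt W\cdot20w/W=0.24\,w/\mu$.
\end{proof}

\section{Lattice models of tangles}\label{s4}

A {\em step} is a segment joining two points of $\Z^3$ whose coordinates differ by at most $1$; diagonal steps are allowed. A {\em lattice} tangle or braid is an embedded one made of steps. We allow its endpoints to share $x$-coordinates, and we let it represent its image under the shear $(x,y,z)\mapsto(x+\varepsilon y,y,z)$ for small $\varepsilon>0$. Its endpoints are thus ordered lexicographically by $(x,y)$. Write $[s]=\{0,1,\dots,s-1\}$.

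The point of the following lemma is that $s^2$ strands can be rearranged within a height proportional to $s$.

\begin{lemma}\label{routing}
Let $P,P'\subset[s]^2$ each have $m$ points. Every layered braid on $m$ strands is represented by a lattice braid in $[0,4s]^2\times[0,40s]$ that joins $P\times\{0\}$ to $P'\times\{40s\}$ and rises by one unit at each step.
\end{lemma}

\begin{proof}
An {\em $x$-slide} changes the $x$-coordinates of a set of points of $[4s]^2$, keeping the points in $[4s]^2$ and preserving their strict order in each row $y={\rm const}$. A {\em $y$-slide} is defined in the same way with columns.

A slide is realized by a lattice braid of height $4s$. A coordinate that changes from $u$ to $u'$ is given the value $\lfloor u+t(u'-u)/(4s)\rfloor$ at the height $t=0,1,\dots,4s$. This value changes by at most $1$ at each step. Two points on the same line stay in strict order, because their unrounded coordinates always differ by at least $1$. So the braid is embedded, and linear interpolation is an isotopy from it to the braid with straight strands. In the diagram of the straight braid, two strands cross exactly when the slide reverses their lexicographic order. In particular a $y$-slide has no crossings.

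Color the points of $P$, in lexicographic order, by the colors at the bottom of the given braid. Write $c$ for the color of a point, and perform the two slides
$$
x\mapsto3x+2-c,\qquad y\mapsto y+sc.
$$
The first reverses the order of two points only if they are in the same column and the one with larger $y$ has larger color. So at each of its crossings the overpass has the larger color. After it every column has a single color, so the second map is indeed a slide. The points of color $c$ now lie in the band $sc\le y<s(c+1)$.

Number the points of each color $0,1,2,\dots$ in lexicographic order, and write the number of a point as $sa+r$ with $a,r\in[s]$. Perform in turn
$$
x\mapsto x+a,\qquad y\mapsto sc+r,\qquad x\mapsto a.
$$
The first of these is a slide because $a$ is nondecreasing along the numbering. After it, points of one color in one column have the same $a$ and so are ordered by $r$. Hence the second is a slide. After that, the points in one row have the same $c$ and $r$ and so are ordered by $a$. Hence the third is a slide. All three preserve the lexicographic order within each color and keep each color in its band. So at each of their crossings the overpass again has the larger color.

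The colored configuration reached after these five slides depends only on the number of points of each color. Starting from $P'$, colored by the top of the given braid, we therefore reach the same configuration. The five slides for $P$, followed by the five for $P'$ in reverse, form a layered braid with the prescribed colors at its bottom and top. This is the given braid.
\end{proof}

For positive integers $p\le S$, an {\em $(S,p)$-model} of a tangle is a lattice tangle that represents it, lies in $[0,S]^3$, and has its endpoints in $[p]^2\times\{S\}$.

\begin{lemma}\label{packing}
Let $q\ge2$ be an integer and $k\le q^3$. Suppose that we are given $(S,p)$-models of $\T_0,\dots,\T_{k-1}$, with $N$ steps and $E$ endpoints in all. Let $\T$ be obtained from $\T_0\sqcup\dots\sqcup\T_{k-1}$ by fewer than $q^3$ moves. Let $p'$ and $S'$ be positive integers such that $\T$ has at most $(p')^2$ endpoints and
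$$
p'\le2q^2p,\qquad S'\ge100(qS+q^5p).
$$
Then $\T$ has an $(S',p')$-model with at most $N+2S'E$ steps.
\end{lemma}

\begin{proof}
Write $i=aq^2+bq+c$ with $a,b,c\in[q]$, and translate the model of $\T_i$ by
$$
(x_i,y_i,z_i)=\big(ip+a(S+1),\ b(S+1),\ c(S+1)\big).
$$
Prolong its endpoints vertically to the height $q(S+1)$. The result lies in the union $U_i$ of the translated cube and the vertical column that stands on that cube over the square $[x_i,x_i+p-1]\times[y_i,y_i+p-1]$.

The sets $U_i$ are pairwise disjoint. Those with different $a$ have disjoint $x$-ranges, and those with different $b$ have disjoint $y$-ranges. If $a$ and $b$ agree, the cubes have disjoint $z$-ranges, and the higher one is shifted by at least $p$ in the $x$-direction, so that it and its column miss the column of the lower one.

Horizontal contraction toward the vertical line through $(x_i,y_i)$ maps $U_i$ into itself. Since $x_{i+1}\ge x_i+p$, these contractions preserve the order of all the endpoints, and they eventually give the tangles disjoint $x$-ranges. So we have a lattice representative of $\T_0\sqcup\dots\sqcup\T_{k-1}$. It lies in $[0,s]^3$ and its endpoints lie over $[s]^2$, where $s=q(S+1)+q^3p$.

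Put $d=q^2p$. Then $E\le q^3p^2\le d^2$ and $2d\le s$. Apply Lemma \ref{routing} to the trivial braid to bring the endpoints into $[2d]^2$. This takes height $40s$.

Now carry out the moves one at a time. For a given move, divide the top endpoints of its braid, in order, into blocks numbered $t=0,1,\dots$, each block being a pair to be capped or a single uncapped point. Place the first point of block $t$ at $(\lfloor t/d\rfloor,\,2(t\bmod d))$, and its second point, if any, one unit further in the $y$-direction. These positions lie in $[2d]^2$ and are in lexicographic order. Realize the braid with these top positions by Lemma \ref{routing}. Then join each pair by a horizontal step and raise the other endpoints by one unit. The move takes height $80d+1$.

Finally, use the trivial braid to bring the remaining endpoints into $[p']^2$, which takes height $80d$. The total height so far is at most
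$$
41s+82q^3d\le82qS+41q^3p+82q^5p\le100(qS+q^5p)\le S',
$$
and the horizontal coordinates lie between $0$ and $4s\le S'$. Prolong the endpoints to the height $S'$. Apart from at most $E/2$ caps, every added step raises one of the $E$ strands by one unit. So at most $2S'E$ steps have been added.
\end{proof}

\section{The ropelengths of alternating links}\label{s5}

We use two standard facts about thickness \cite{CKS,LSDR}. A link of positive thickness is of class $C^{1,1}$. Its thickness is the smaller of its infimal radius of curvature and half the length of its shortest doubly critical chord, that is, a chord normal to the link at both ends.

\begin{theorem}\label{LowerT}
For every link $L$ we have $R(L)>2.7\,\alpha(L)$.
\end{theorem}

\begin{proof}
First let $\gamma$ be a smooth representative of $L$ with thickness at least one and length $\ell(\gamma)$. Almost every unit vector $\bv$ gives a regular projection, so we may average Lemma \ref{direction} over the unit sphere.

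Fix a point of $\gamma$ and write $\bt\times\bt'=\kappa\bb$, where $0\le\kappa\le1$ and $\bb$ is a unit vector normal to $\bt$. Define $\phi,\psi\in[0,\pi/2]$ by
$$
|\bt\cdot\bv|=\sin\phi,\qquad|\bb\cdot\bv|=\cos\phi\cos\psi.
$$
The uniform probability measure on the sphere becomes $\frac2\pi\cos\phi\,d\psi\,d\phi$, and
$$
|\theta'|=\frac{|(\bt\times\bt')\cdot\bv|}{1-(\bt\cdot\bv)^2}\le\frac{\cos\psi}{\cos\phi}.
$$
So the average of the integrand of Lemma \ref{direction} at this point is at most
\begin{align*}
I&=\frac2\pi\int_0^{\pi/2}\!\!\int_0^{\pi/2}\max\Big\{\cos\psi,\ \frac\pi4\sin2\phi\Big\}\,d\psi\,d\phi\\
&=\frac2\pi\int_0^{\pi/2}g\Big(\frac\pi4\sin2\phi\Big)\,d\phi,
\end{align*}
where $g(u)=\sqrt{1-u^2}+u\arcsin u$. Since $g'(u)=\arcsin u$, the Taylor series $1+u^2/2+u^4/24+\cdots$ of $g$ has nonnegative coefficients. Their sum is $g(1)=\pi/2<1+\frac12+\frac1{24}+0.03$. Hence
$$
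g(u)\le1+\frac{u^2}2+\frac{u^4}{24}+0.03\,u^6\qquad(0\le u\le1).
$$
The mean values of $\sin^2$, $\sin^4$ and $\sin^6$ are $1/2$, $3/8$ and $5/16$, and $(\pi/4)^2<0.617$. Therefore
$$
I\le1+\frac{0.617}4+\frac{0.617^2}{64}+\frac{3\cdot0.617^3}{320}<1.163,
$$
and $\pi\alpha(L)\le1.163\,\ell(\gamma)$.

Now let $\gamma$ be any representative of thickness at least one. Mollifying its arclength parametrization gives smooth curves that converge to $\gamma$ in $C^1$ and have curvature at most $1+o(1)$. By this curvature bound, the two ends of a doubly critical chord of these curves cannot approach each other along the curve. So such chords can accumulate only at doubly critical chords of $\gamma$. The smooth curves are thus eventually of type $L$, with thickness at least $1-o(1)$ and length $\ell(\gamma)+o(1)$. Rescaling them and passing to the limit, we obtain
$$
R(L)\ge\frac{\pi}{1.163}\,\alpha(L)>2.7\,\alpha(L).
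$$
\end{proof}

\begin{theorem}\label{UpperT}
There is a constant $a_0$ such that $R(L)\le a_0Cr(L)$ for every link $L$ with no split unknotted component, and in particular for every nontrivial knot.
\end{theorem}

\begin{proof}
Each connected component of a minimal diagram of $L$ has a crossing, and ropelength is subadditive under split union. So it suffices to show that a link with a connected diagram $D$ of $n\ge1$ crossings has ropelength at most $a_0n$. Draw $D$ as in Section \ref{s3}, with $V=11n$ vertices. Put $Q=600$ and $q=3Q^4$, and for $j\ge0$ put
$$
\mu_j=Q^{6j},\qquad W_j=10^8\mu_j^2,\qquad p_j=10^4Q^{3j},\qquad S_j=S_0Q^{5j},
$$
where the integer $S_0$ is chosen below. A piece of $\mu_j$-weight at most $W_j$ has at most $W_j/\mu_j=p_j^2$ ends.

We first divide $D$. Choose $M$ with $W_M\ge V$, and let $D$ be the only piece of level $M$. For $j=M,\dots,1$, obtain the pieces of level $j-1$ by applying Lemma \ref{division}, with $\mu=\mu_{j-1}$, to each piece of level $j$. Then a piece $A$ of level $j$ has $\mu_j$-weight at most $W_j$. Its $\mu_{j-1}$-weight is no larger, so it is divided by at most $20Q^{12}<q^3$ cuts. A move on a consecutive group of endpoints is also a move on the whole tangle, since the idle strands may be colored arbitrarily. So by Lemma \ref{onemove}, $\T(A)$ is obtained by fewer than $q^3$ moves from the tangles of its at most $q^3$ parts, placed side by side in a suitable order.

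Let $E_j$ be the total number of ends of the pieces of level $j$. We claim that
\begin{equation}\label{ends}
E_j\le V/\mu_j.
\end{equation}
We have $E_M=0$. If \eqref{ends} holds for $j$, then the pieces of level $j$ have total $\mu_{j-1}$-weight at most $2V$, and Lemma \ref{division} gives
$$
E_{j-1}\le\frac V{\mu_j}+\frac{2V}{4\mu_{j-1}}\le\frac V{\mu_{j-1}}.
$$
This proves the claim.

We now build models, starting at level $0$. If $A$ has at most $10^8$ vertices and ends, then $\T(A)$ has a diagram made of at most $3\cdot10^8$ straight segments. So the tangles that can occur at level $0$ belong to a finite list that does not depend on $D$. Each of them has an $(S,p_0)$-model for all large $S$: take any lattice representative in the positive octant, bring its endpoints into $[p_0]^2$ by Lemma \ref{routing}, and prolong them vertically. Fix $S_0\ge q^4p_0$ large enough for the whole list. There are at most $V+E_0\le2V$ pieces of level $0$, and the model of each has at most $(S_0+1)^3$ steps.

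For $j\ge1$ we have $p_j\le2q^2p_{j-1}$ and $q^4p_{j-1}\le S_{j-1}$. The latter gives
$$
100(qS_{j-1}+q^5p_{j-1})\le200\,qS_{j-1}=S_j.
$$
So Lemma \ref{packing} yields, by induction, an $(S_j,p_j)$-model of $\T(A)$ for each piece $A$ of level $j$. At most $2S_jE_{j-1}$ steps are added in passing from level $j-1$ to level $j$. By \eqref{ends}, the number of steps in the resulting model of the link $\T(D)$ is at most
$$
2V(S_0+1)^3+2VS_0\sum_{j\ge1}Q^{5j-6(j-1)}\le11\big(2(S_0+1)^3+4S_0Q^5\big)\,n.
$$

Finally, round every corner of this model by a circular arc of a fixed small radius. Up to translation, only finitely many configurations of steps can occur within a given distance of a lattice point. Hence the radius can be chosen independently of the link so that the link type is preserved and the rounded link has thickness at least an absolute constant $\delta>0$. Its length is at most $\sqrt3$ times the number of steps, and scaling by $1/\delta$ gives the theorem.
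\end{proof}

\begin{theorem}\label{MainT}
Every alternating link $L$ satisfies
$$
R(L)>2.7\,(Cr(L)+2).
$$
If $L$ has no split unknotted component, then also $R(L)\le a_0Cr(L)$.
\end{theorem}

\begin{proof}
By Theorems \ref{LowerT} and \ref{UpperT} we need only the known inequality $\alpha(L)\ge Cr(L)+2$. Let $F_L(v,z)$ be the Kauffman polynomial. Morton and Beltrami \cite{MB} proved that $\alpha(L)\ge{\rm breadth}_v(F_L)+2$ for every link. By Thistlethwaite \cite{Thistlethwaite}, ${\rm breadth}_v(F_L)\ge Cr(L)$ if $L$ is alternating and non-split. This settles the non-split case.

In general, the connected components of an alternating diagram of $L$ represent non-split alternating links $L_1,\dots,L_k$ \cite{Menasco}. A grid diagram of $L$ is the union of grid diagrams of the $L_i$, so
$$
\alpha(L)\ge\sum_i\alpha(L_i)\ge\sum_i(Cr(L_i)+2)\ge Cr(L)+2.
$$
\end{proof}

\begin{remark}{\em
For non-split alternating links the theorem of Dynnikov and Prasolov can be avoided. The proof of Theorem \ref{LowerT} bounds $-\TB(L)-\TB(L^*)$ directly, and this number is at least ${\rm breadth}_v(F_L)+2$ by the Kauffman bound on $\TB$, which goes back to Rudolph \cite{Rudolph}.}
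\end{remark}

\begin{remark}{\em
Theorem \ref{MainT} shows that the linear order in Theorem \ref{UpperT} is optimal, and that no lower bound for alternating links can be superlinear. We have not determined the best constants. The unknot has ropelength $2\pi$ and arc index $2$, so the best constant in Theorem \ref{LowerT} lies between $2.7$ and $\pi$. We do not know whether $R(L)\ge\pi\alpha(L)$ always holds. The best slope in the lower bound of Theorem \ref{MainT} is at most about $7.3$, the length per crossing of the tightest known $(2,n)$ torus knots for large $n$ (see \cite{Klotz}). The constant $a_0$ given by our proof is extremely large, and we have made no attempt to reduce it.}
\end{remark}

\end{document}
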